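\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Fact}{Fact}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ind}{ind}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sS}{\mathsf S}
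\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\Xt}{\tilde X}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}

\title[The Lusztig--Vogan bijection in arbitrary characteristic]
{Quasi-exceptional sets and the Lusztig--Vogan bijection in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bezrukavnikov obtained the perverse coherent $t$-structure on the nilpotent cone of a complex simple group from a quasi-exceptional set, and Achar extended this to good characteristic. We prove the theorem for every connected reductive group in every characteristic, for the affinizations of the unipotent, the nilpotent and the coadjoint Springer resolutions. For the nilpotent cone itself it holds exactly when the characteristic is not a torsion prime. Along the way we remove the hypothesis on the characteristic from the vanishing theorem of Broer and Kumar--Lauritzen--Thomsen for line bundles on $T^*(G/B)$. We deduce a Lusztig--Vogan bijection in all characteristics, and a uniform proof that there are finitely many unipotent classes and nilpotent orbits.
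\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p\geq0$, let $B$ be a Borel subgroup with unipotent radical $U$, and let $\g,\fb,\fu$ be their Lie algebras. We write $\Lambda\supset\Lambda^+$ for the weights and the dominant weights, and put $d=\dim G/B$. Consider one of the following $G$-varieties $Y$, with a $B$-stable subvariety $Y_B$:
$$
{\rm(U)}\ \ G\supset U;\qquad {\rm(N)}\ \ \g\supset\fu;\qquad
{\rm(N^*)}\ \ \g^*\supset\fb^\perp .
$$
Set $\Xt=G\times^BY_B$; in the last case this is $T^*(G/B)$. The image $X_0$ of $\Xt$ in $Y$ is the unipotent variety, the nilpotent cone or the dual nilpotent cone. We have the Stein factorization
$$\Xt\overset{\pi}{\longrightarrow}X=\Spec\Gamma(\Xt,\cO)\overset{f}{\longrightarrow}X_0 .$$
The map $f$ is finite and bijective. For $p=0$ it is an isomorphism and the three cases coincide, but both statements can fail for small $p$. Let $\mathbf O$ be the set of pairs $(O,L)$, where $O\subset X$ is an orbit and $L$ is an irreducible equivariant vector bundle on $O$, up to isomorphism. Equivalently, $L$ is an irreducible representation of the scheme-theoretic stabilizer of a point of $O$.

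For $k=\mathbb C$, Bezrukavnikov \cite{B1} proved that the objects $A_\lambda=R\pi_*\cO(\lambda)$, $\lambda\in\Lambda^+$, form a dualizable quasi-exceptional set generating $\D=D^b(Coh^G(X))$, and that the associated $t$-structure is the perverse coherent one. This gave the bijection $\Lambda^+\leftrightarrow\mathbf O$ predicted by Lusztig and Vogan. Achar \cite{A} proved the same for simply connected $G$ and good $p$. Achar, Hardesty and Riche \cite{AHR} showed, under standard hypotheses which include goodness of $p$, that the bijection is independent of $p$. As far as I know, bad primes have not been treated.

The main result of this paper is that \emph{the theorem of \cite{B1} holds for all $G$ and all $p$, in each of the three cases} (Theorem \ref{main}). The associated $t$-structure is again the perverse coherent one, and we get a bijection $\Lambda^+\leftrightarrow\mathbf O$ (Corollary \ref{LV}). Moreover, $\D$ is the derived category of the heart (Proposition \ref{dereq}). For good $p$ the graded form of this last statement is Theorem 1.2 of \cite{A}, and the ungraded form proved here is Conjecture 1.3 of that paper.

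The use of $X$ is forced: the theorem holds on $X_0$ if and only if $f$ is an isomorphism (Theorem \ref{sharp}). This is so for the unipotent variety of a simply connected group in any characteristic. For the nilpotent cone it is so precisely when $p$ is not a torsion prime for $G$.

Two ingredients of the known proofs have to be replaced. The first is the vanishing of $H^{>0}(\Xt,\cO(\lambda))$ for dominant $\lambda$, or more generally when $\pair\lambda\beta\geq-1$ for all positive roots $\beta$. It is due to Broer \cite{Br} for $p=0$, and to Kumar, Lauritzen and Thomsen \cite{KLT} for good $p$. The latter authors construct a Frobenius splitting of $G\times^BU$ for every $p>0$, and need $p$ to be good in order to transfer it to the cotangent bundle. In section \ref{alc} we prove \emph{the vanishing theorem for all $p$} (Theorem \ref{van}) by another method. We attach to every alcove an exceptional set of complexes of sheaves, and show that these sets vary monotonically when the alcove crosses a wall.

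The second ingredient is the theory of nilpotent orbits, which was used to prove that the $A_\lambda$ generate $\D$. We give a formal argument instead, so that the proof of Theorem \ref{main} uses no information on orbits. The theorem then \emph{implies} that the number of orbits is finite, and that the Springer fibers over an orbit $O$ have dimension $\frac12\codim O$ (Corollary \ref{fin}). These facts are known (see \cite{L}, \cite{Sp}, \cite{HS}, \cite{X}), but for $\g$ and $\g^*$ in bad characteristic the proofs known to me go case by case.

\medskip

Section \ref{alc} draws on several earlier ideas. For alcoves next to the origin, our exceptional sets are variants of the standard and costandard exotic sheaves of \cite{B2}, \cite{MR}. The functors $\Theta_\alpha$ are spherical twists. On $T^*(G/B)$ they are, up to normalization, the generators of the braid group action of \cite{BR}, though we never use the braid relations. Families of $t$-structures indexed by alcoves appear in \cite{BM}. That an argument of this kind should survive at bad primes was suggested to me by the Iwahori--Whittaker model of \cite{BGMRR}. In section \ref{mr} we use the formalism of \cite{B1}, and Propositions \ref{W} and \ref{homs} are proved by the arguments of that paper.

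I do not compute the bijection explicitly, and I do not compare the bijections obtained in the three cases, or for different $p$.

\section{Exceptional sets attached to alcoves}\label{alc}

\subsection{Notations}
Functors on sheaves are derived, and $\Hom^\bullet=\bigoplus_n\Hom^n$. An object of a triangulated category is \emph{filtered by} some objects if it is a finite iterated extension of them. ``Generated'' refers to shifts and cones, without taking direct summands. For a triangulated subcategory $\cC$ we write $F\equiv F'\bmod\cC$ if $F$ and $F'$ are joined by a zigzag of morphisms with cones in $\cC$. The quotient functor by $\cC$ is fully faithful on the orthogonals $\cC^\perp$ and ${}^\perp\cC$. Hence two congruent objects lying in the same orthogonal are isomorphic.

The roots of $B$ are negative. We write $\mu\leq\nu$ if $\nu-\mu$ is a sum of positive roots. Let $W$ be the Weyl group, $w_0$ its longest element, and $\rho$ the half-sum of the positive roots. Fix a $W$-invariant Euclidean norm on $\Lambda_{\mathbb R}$. For a simple root $\alpha$, let $s_\alpha$ be the reflection and $P_\alpha\supset B$ the minimal parabolic. A $B$-module $M$ defines a vector bundle $M\otimes\cO$ on any variety over $G/B$, and the character $k_\mu$ gives $\cO(\mu)$.

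\begin{Fact}[{\cite[II.4.10, II.4.13, II.5.4, II.4.20]{J}}]\label{B}
a) The space $H^\bullet(B,k_\chi)$ is finite dimensional. It vanishes unless $\chi\leq0$, and is $k$ in degree $0$ for $\chi=0$.

b) If $V$ is a Weyl module and $\pair\chi\alpha\geq-1$ for all simple $\alpha$, then $\Ext_B^{>0}(V,k_\chi)=0$.

c) The regular representation $k[G]$ has an exhaustive increasing filtration by duals of Weyl modules.
\end{Fact}

\begin{Lem}\label{lines}
The category $D^b(Coh^G(\Xt))$ is generated by the $\cO(\mu)$, $\mu\in\Lambda$. In cases {\rm(N)} and {\rm(N$^*$)}, with $\Gm$ dilating the fibers, $D^b(Coh^{G\times\Gm}(\Xt))$ is generated by their twists by characters of $\Gm$.
\end{Lem}

\begin{proof}
We work with $B$-equivariant $k[Y_B]$-modules. Each is a quotient of some $M\otimes k[Y_B]$, and $Y_B$ is smooth. So it suffices to treat an equivariant module $P$ which is projective over $k[Y_B]$. The sum of the positive coroots makes $k[Y_B]$ a positively graded polynomial ring, so $P$ is graded free. A weight vector of lowest degree is a $B$-eigenvector and belongs to a basis. Divide by it and use induction on the rank. The same proof applies to $B\times\Gm$.
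\end{proof}

In \ref{tw}--\ref{wc} we assume that $G$ is semisimple and simply connected. Let $\fv$ be $\fu$ or $\fb^\perp$, and put
$$E=G\times^B\fv,\qquad \E=D^b(Coh^{G\times\Gm}(E)),$$
where $\fv^*$ has degree $2$. Denote by $F\{a\}$ the shift of grading for which $\cO\{a\}$ is generated in degree $a$. Set
$$\HH(F,F')=\bigoplus_{a,n}\Hom(F\{a\}[n],F'),$$
and call $n-a$ the \emph{level} of the summand indexed by $(a,n)$. Replacing $F'$ by $F'\{a\}[n]$ raises all levels by $n-a$. We have $\HH(\cO(\mu),\cO(\nu))=H^\bullet(B,\Sym\fv^*\otimes k_{\nu-\mu})$. So Fact \ref{B}(a) and Lemma \ref{lines} show that all $\HH(F,F')$ are finite dimensional, and that
\begin{equation}\label{exc}
\HH(\cO(\mu),\cO(\nu))=0\ \text{ unless }\mu\geq\nu,\qquad \HH(\cO(\mu),\cO(\mu))=k.
\end{equation}
For $\Sigma\subset\Lambda$, let $\E_\Sigma$ be the subcategory generated by all $\cO(\sigma)\{a\}$ with $\sigma\in\Sigma$.

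\subsection{Twist functors}\label{tw}
Fix a simple root $\alpha$ and write $s=s_\alpha$. The sum $\fv_\alpha$ of the weight spaces of $\fv$ of weight other than $-\alpha$ is a $P_\alpha$-module. Thus $E_\alpha=G\times^B\fv_\alpha$ has a closed embedding $\iota:E_\alpha\to E$, and a $\mathbb P^1$-fibration $\varpi:E_\alpha\to G\times^{P_\alpha}\fv_\alpha$ with relative canonical bundle $\cO(-\alpha)$. There is an exact sequence
\begin{equation}\label{div}
0\to\cO(\alpha)\{2\}\to\cO\to\cO_{E_\alpha}\to0.
\end{equation}
The functor $\sS=\iota_*\varpi^*(-)\otimes\cO(-\rho)$ has left and right adjoints
$$\sL F=\varpi_*\iota^*(F(\rho-\alpha))[1],\qquad \sR=\sL\{-2\}[-2].$$
Using the standard dg enhancements, we define functors $\sT,\sT'$ by the triangles
\begin{equation}\label{tri}
\sS\sR\to{\rm id}\to\sT,\qquad \sT'\to{\rm id}\to\sS\sL
\end{equation}
built on the counit and the unit. The functor $\sS\sL$ is left adjoint to $\sS\sR$, and this adjunction takes the unit to the counit. Hence $\sT'$ is left adjoint to $\sT$. Put $\Theta_\alpha=\sT\{1\}$.

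\begin{Lem}\label{twist}
a) $\Theta_\alpha$ is an autoequivalence of $\E$. For every $F$, the object $\Theta_\alpha^{-1}F$ is filtered by $\Theta_\alpha F$, $F\{1\}[1]$ and $F\{-1\}$.

b) For an equivariant sheaf $\F$ on $G\times^{P_\alpha}\fv_\alpha$ we have $\Theta_\alpha\sS\F\cong\sS\F\{-1\}[-1]$.

c) Let $n=\pair\mu\alpha$. Then
\begin{align*}
\Theta_\alpha\cO(\mu)&\equiv\cO(s\mu)\{-1\}\bmod\E_{\{\mu-j\alpha\,\mid\,0<j<n\}}&&\text{if }n>0;\\
\Theta_\alpha\cO(\mu)&\equiv\cO(s\mu)\{1\}\bmod\E_{\{\mu+j\alpha\,\mid\,0\leq j<-n\}}&&\text{if }n\leq0.
\end{align*}
\end{Lem}

\begin{proof}
The cohomology of line bundles on $P_\alpha/B$ shows that $\sS\sR\cO(\mu)$ is filtered by the following objects, each taken once:
\begin{equation}\label{SR}
\begin{array}{lll}
\cO_{E_\alpha}(\mu-j\alpha)\{-2\}[-1],&1\leq j\leq n,&\text{if }n\geq0;\\
\cO_{E_\alpha}(\mu+j\alpha)\{-2\}[-2],&0\leq j<-n,&\text{if }n<0.
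\end{array}
\end{equation}

(a) By \eqref{SR} we have $\sT\cO=\cO=\sT'\cO$. The counit $\cO_{E_\alpha}(\rho-\alpha)\{-2\}[-1]\to\cO(\rho)$ spans the space of such morphisms, since that space is $\End(\sR\cO(\rho))=k$. So it is a nonzero multiple of the connecting map of a twist of \eqref{div}. Similarly, the unit $\cO(\rho-\alpha)\to\sS\sL\cO(\rho-\alpha)=\cO_{E_\alpha}(\rho-\alpha)$ is a nonzero multiple of the restriction map. Therefore
\begin{equation}\label{Trho}
\sT\cO(\rho)\cong\cO(\rho-\alpha)\{-2\},\qquad \sT'\cO(\rho-\alpha)\cong\cO(\rho)\{2\}.
\end{equation}
Consider the adjunction maps $\sT'\sT F\to F$ for $F=\cO,\cO(\rho)$, and $F\to\sT\sT'F$ for $F=\cO,\cO(\rho-\alpha)$. They are nonzero maps between isomorphic line bundles, so they are isomorphisms by \eqref{exc}.

By the projection formula, all our functors and adjunction maps commute with tensoring by a $P_\alpha$-module $M$. The twists of the objects $M\otimes\cO$ and $M\otimes\cO(\rho)$ generate $\E$. Indeed, the weight filtrations of the modules $M=\ind_B^{P_\alpha}k_\chi$ produce all $\cO(\mu)$ with $\pair\mu\alpha=0,1,-1,2,\dots$ in turn. The same holds with $\rho-\alpha$ in place of $\rho$, using the order $0,-1,1,-2,\dots$. Hence $\sT'=\sT^{-1}$.

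By \eqref{tri}, $\sT'F$ is filtered by $\sS\sL F[-1]=\sS\sR F\{2\}[1]$ and $F$. So it is filtered by $\sT F\{2\}$, $F\{2\}[1]$ and $F$. It remains to apply $\{-1\}$.

(b) Apply $\varpi_*$ to the truncation triangle
$$\varpi^*\F\to\iota^!\iota_*\varpi^*\F\to(\varpi^*\F)(-\alpha)\{-2\}[-1].$$
We find that the cone of the unit $\F\to\sR\sS\F$ is $\F\{-2\}[-2]$. Since the composition $\sS\F\to\sS\sR\sS\F\to\sS\F$ is the identity, $\sT\sS\F\cong\sS\F\{-2\}[-1]$.

(c) Let $\cC$ be the subcategory in the statement. For $n=0$ the claim is clear from \eqref{SR}. For $n<0$ we have $\cO(\mu)\in\cC$, and \eqref{SR}, \eqref{div} give
$$\sT\cO(\mu)\equiv\sS\sR\cO(\mu)[1]\equiv\cO_{E_\alpha}(s\mu-\alpha)\{-2\}[-1]\equiv\cO(s\mu)\bmod\cC.$$
For $n>0$ the same formulas show that $\sT\cC\subset\cC$. Take $M=\ind_B^{P_\alpha}k_{\mu-\rho}$. Modulo $\cC$ we have $M\otimes\cO(\rho)\equiv\cO(\mu)$ and $M\otimes\cO(\rho-\alpha)\equiv\cO(s\mu)$. Now tensor the first isomorphism in \eqref{Trho} with $M$.
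\end{proof}

\subsection{The exceptional sets}

\begin{Lem}\label{proj}
Let $\Sigma\subset\Lambda$ be finite and $\mu\notin\Sigma$. There are objects $\nabla_\mu(\Sigma)\in\E_\Sigma^\perp$ and $\Delta_\mu(\Sigma)\in{}^\perp\E_\Sigma$ congruent to $\cO(\mu)$ modulo $\E_\Sigma$, unique up to isomorphism. The first depends only on $\mu$ and on $\{\sigma\in\Sigma\mid\sigma>\mu\}$, and $\HH(\cO(\mu),\nabla_\mu(\Sigma))=k$, in bidegree $(0,0)$.
\end{Lem}

\begin{proof}
Start with $F=\cO(\mu)$, and run through the elements $\sigma>\mu$ of $\Sigma$, taking smaller ones first. At each step replace $F$ by the cone of the evaluation map $\HH(\cO(\sigma),F)\otimes\cO(\sigma)\to F$. By \eqref{exc} this kills $\HH(\cO(\sigma),F)$, and does not change $\HH(\cO(\sigma'),F)$ unless $\sigma'\geq\sigma$. For $\sigma'\not\geq\mu$ the latter space is zero from the start. The result is $\nabla_\mu(\Sigma)$. The construction of $\Delta_\mu(\Sigma)$ is dual.
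\end{proof}

A point $x\in\Lambda_{\mathbb R}$ is \emph{regular} if $\pair x\beta\notin\mathbb Z$ for all roots $\beta$. The components of the set of regular points are the \emph{alcoves}. Let $C$ be the alcove on which $0<\pair x\beta<1$ for all $\beta>0$. For $\xi\in\Lambda_{\mathbb R}$, let $\ell(\xi)$ be the number of roots $\beta>0$ with $\pair\xi\beta<0$. Put
$$\Sigma(x,\mu)=\{\sigma\in\Lambda:\ |\sigma-x|<|\mu-x|\}.$$
For regular $x$ we define $\cO^x_\mu$, $\nabla^x_\mu$, $\Delta^x_\mu$ by applying the shift $\{-\ell(\mu-x)\}$ to
$$\cO(\mu),\qquad\nabla_\mu(\Sigma(x,\mu)),\qquad\Delta_\mu(\Sigma(x,\mu)).$$

A \emph{move at $x$} is a pair $(\Theta,g)$, where $\Theta$ is an autoequivalence of $\E$ commuting with $\{1\}$ and $g\in W\ltimes\Lambda$, such that
$$\Theta\cO^x_\mu\equiv\cO^{gx}_{g\mu}\bmod\E_{\Sigma(gx,g\mu)}\qquad\text{for all }\mu.$$
Note that $\Sigma(gx,g\mu)=g\Sigma(x,\mu)$. Let $\Sigma$ be a finite set which contains $\Sigma(x,\mu)$ whenever it contains $\mu$. Then a move satisfies
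\begin{equation}\label{balls}
\Theta\E_\Sigma=\E_{g\Sigma};
\end{equation}
this follows by induction, removing from $\Sigma$ a point farthest from $x$. Consequently moves can be composed and inverted, and
$$\Theta\nabla^x_\mu\cong\nabla^{gx}_{g\mu},\qquad\Theta\Delta^x_\mu\cong\Delta^{gx}_{g\mu}.$$
Tensoring by $\cO(\lambda)$, together with the translation by $\lambda$, is a move at every regular point.

\begin{Lem}\label{moves}
Let $x$ be regular.

a) If $0<\pair x\alpha<1$, then $(\Theta_\alpha,s_\alpha)$ is a move at $x$.

b) For each $w\in W$ there is a move $(\Theta,g)$ at $x$ such that $g$ has linear part $w$. If $x\in WC$, one can take $g=w$, and for $\Theta$ a product of functors $\Theta_\alpha^{\pm1}$.
\end{Lem}

\begin{proof}
(a) Put $s=s_\alpha$, $t=\pair x\alpha$ and $n=\pair\mu\alpha$. The difference $\ell(s\mu-sx)-\ell(\mu-x)$ is $1$ for $n>0$ and $-1$ for $n\leq0$. This matches the shifts in Lemma \ref{twist}(c). Let $\sigma$ be one of the weights discarded there, and let $m=\pair\sigma\alpha$. We need $|\sigma-sx|<|s\mu-sx|$. Since $\sigma-s\mu\in\mathbb Z\alpha$, this means that $|m+t|<|n-t|$. If $n>0$, then $|m+t|\leq n-2+t<n-t$. If $n<0$, then $n\leq m\leq-n-2$, so $|m+t|<|n|<|n-t|$.

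(b) Any regular point can be brought into the strip $0<\pair x\alpha<1$ by translating by an integer multiple of $\rho$. This proves the first claim. For the second, use $\Theta_\alpha$ or $\Theta_\alpha^{-1}$ at each step, according to the sign of $\pair x\alpha$.
\end{proof}

Let $\K^x$ be the class of objects filtered by the $\nabla^x_\mu\{a\}[n]$ with $\mu\in\Lambda$ and $n\geq a$. A move takes $\K^x$ onto $\K^{gx}$.

\begin{Prop}\label{excx}
a) If $\mu-x$ is dominant, then $\nabla_\mu^x=\cO(\mu)$. If it is antidominant, then $\Delta^x_\mu=\cO(\mu)\{-d\}$.

b) $\HH(\Delta^x_\nu,\nabla^x_\mu)$ is zero for $\nu\neq\mu$, and is $k$ in bidegree $(0,0)$ for $\nu=\mu$.

c) $\nabla^x_\mu$ and $\K^x$ depend only on the alcove of $x$.

d) If $\HH(\Delta^x_\mu,F)$ is concentrated in levels $\geq0$ for all $\mu$, then $F\in\K^x$.
\end{Prop}

\begin{proof}
If $\mu-x$ is dominant and $\nu>\mu$, then $|\nu-x|>|\mu-x|$. By \eqref{exc} this gives the first half of (a); the second half is similar. When $\mu-x$ is dominant, it also gives
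\begin{equation}\label{closed}
\HH(\cO(\nu),\nabla^x_\mu)=0\quad\text{if }\nu\neq\mu,\ |\nu-x|\leq|\mu-x|.
\end{equation}
By Lemma \ref{moves}(b) and \eqref{balls}, formula \eqref{closed} then holds for all $\mu$.

In (b), the case $|\nu-x|>|\mu-x|$ follows from the definition of $\Delta^x_\nu$. The other cases with $\nu\ne\mu$ follow from \eqref{closed}. For $\nu=\mu$ the space equals $\HH(\cO^x_\mu,\nabla^x_\mu)$, and Lemma \ref{proj} applies.

For $x'$ near $x$, the set $\Sigma(x',\mu)$ contains $\Sigma(x,\mu)$ and consists of weights $\nu$ as in \eqref{closed}. So $\nabla^{x'}_\mu\cong\nabla^x_\mu$ by uniqueness, which proves (c).

For (d), list the weights as $\mu_1,\mu_2,\dots$ by nondecreasing distance from $x$, and put $\E_r=\E_{\{\mu_1,\dots,\mu_r\}}$. The category $\E_r$ is generated by $\E_{r-1}$ and the twists of $\nabla^x_{\mu_r}$. The latter object lies in $\E_{r-1}^\perp$ by \eqref{closed}, and $\HH(\nabla^x_{\mu_r},\nabla^x_{\mu_r})=k$. So any $F\in\E_r$ fits in a triangle $F'\to F\to F''$, where $F'\in\E_{r-1}$ and $F''$ is a finite sum of objects $\nabla^x_{\mu_r}\{a\}[n]$. By (b), the pairs $(a,n)$ which occur are the bidegrees of $\HH(\Delta^x_{\mu_r},F)$, and $F'$ again satisfies the hypothesis of (d). We conclude by induction on $r$.
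\end{proof}

\subsection{Crossing a wall}\label{wc}

\begin{Prop}\label{wall}
Let $C^+$ and $C^-$ be alcoves with a common wall $\pair x\beta=m$, where $\beta>0$ and $\pair x\beta>m$ on $C^+$. Then $\K^{C^+}\subset\K^{C^-}$.
\end{Prop}

\begin{proof}
If $\beta$ is not simple, choose a simple $\alpha$ such that $s_\alpha\beta$ is a positive root of smaller height. After a translation both alcoves lie in the strip $0<\pair x\alpha<1$. The move $(\Theta_\alpha,s_\alpha)$ then replaces $(C^\pm,\beta)$ by $(s_\alpha C^\pm,s_\alpha\beta)$. Thus we may assume that $\beta=\alpha$ is simple and, translating again, that $m=0$. Then $C^-=sC^+$, where $s=s_\alpha$. Write $\nabla^\pm_\mu$ for the objects attached to $C^\pm$. By Lemma \ref{moves}(a),
\begin{equation}\label{pm}
\Theta_\alpha\nabla^+_\mu\cong\nabla^-_{s\mu}\qquad\text{for all }\mu.
\end{equation}

Fix $\mu$ with $n=\pair\mu\alpha\geq0$. Choose a general point $x$ of the common face. Then $\mu$ and $s\mu$ are the only weights at distance $|\mu-x|$ from $x$. Let $x^\pm=x\pm\epsilon\alpha$ with $\epsilon>0$ small. The sets $\Sigma(x^+,\mu)$ and $\Sigma(x^-,\mu)$ differ at most by the weight $s\mu\leq\mu$. By Lemma \ref{proj}, the objects $\nabla^\pm_\mu$ differ only through the shifts $\{-\ell(\mu-x^\pm)\}$.

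If $n=0$, we get $\nabla^+_\mu\cong\nabla^-_\mu\{-1\}\in\K^{C^-}$. If $n>0$, we get $\nabla^+_\mu\cong\nabla^-_\mu$; call this object $F$. By \eqref{pm} we have $\Theta_\alpha F\cong\nabla^-_{s\mu}$ and $\Theta_\alpha^{-1}F\cong\nabla^+_{s\mu}$. So Lemma \ref{twist}(a) says that $\nabla^+_{s\mu}$ is filtered by
$$\nabla^-_{s\mu},\qquad\nabla^-_\mu\{1\}[1],\qquad\nabla^-_\mu\{-1\}.$$
All three lie in $\K^{C^-}$. Thus $\K^{C^-}$ contains $\nabla^+_\nu$ for every $\nu$.
\end{proof}

\subsection{The vanishing theorem}

\begin{Thm}\label{van}
Let $G$ be connected reductive, with $p$ arbitrary. Suppose that $\lambda\in\Lambda$ satisfies $\pair\lambda\beta\geq-1$ for all positive roots $\beta$.

a) For $\fv=\fu$ and $\fv=\fb^\perp$ we have $H^m(G/B,\ext j\fv\otimes\cO(\lambda))=0$ whenever $m>j$. In particular $H^m(G/B,\Omega^j(\lambda))=0$ for $m>j$.

b) In each of the three cases, $H^m(\Xt,\cO(\lambda))=0$ for $m>0$.
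\end{Thm}

\begin{proof}
The varieties and bundles in question do not change when $G$ is replaced by the simply connected cover of its derived group. We make this replacement.

(a) A general segment from $-C$ to $C+\lambda$ meets the walls one at a time. For $\beta>0$ the function $\pair x\beta$ starts in $(-1,0)$ and ends above $-1$, so it can cross integers only upwards. Proposition \ref{wall} therefore gives
\begin{equation}\label{mono}
\K^C\otimes\cO(\lambda)=\K^{C+\lambda}\subset\K^{-C}.
\end{equation}

Let $i:G/B\to E$ be the zero section, let $Z=i_*\cO(-\rho)[d]$, and let $V$ be a Weyl module. For each simple $\alpha$, the sheaf $V\otimes i_*\cO(-\rho)$ is of the form $\sS\F$. By Lemma \ref{twist}(b), a product of functors $\Theta_\alpha^{\pm1}$ sends $V\otimes Z$ to $V\otimes Z\{r\}[r]$ for some $r$. Such a shift does not affect levels.

Let $x\in WC$ and $\mu\in\Lambda$. By Lemma \ref{moves}(b) we can make $\mu-x$ antidominant or dominant by such a product. Since $|\pair x\beta|<1$ for all $\beta$, the weight $\mu$ then becomes antidominant or dominant as well. In view of Proposition \ref{excx}(a), the spaces $\HH(\Delta^x_\mu,Z)$ and $\HH(V\otimes Z,\nabla^x_\mu)$ have the same levels as
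$$\HH(\cO(-\eta)\{-d\},Z)\qquad\text{and}\qquad\HH(V\otimes Z,\cO(\eta'))$$
respectively, for some $\eta,\eta'\in\Lambda^+$.

The $(a,n)$ summand of the first space is zero unless $a=d$, and then it is $H^{d-n}(B,k_{\eta-\rho})$. For the second, note that $i^!\cO=\cO(-2\rho)\{-2d\}[-d]$. So its $(a,n)$ summand is zero unless $a=-2d$, and then it is $\Ext_B^{-2d-n}(V,k_{\eta'-\rho})$. By Fact \ref{B}(b), both spaces are concentrated in level $0$.

The first computation and Proposition \ref{excx}(d) show that $Z\in\K^C$. Hence $Z(\lambda)\in\K^{-C}$ by \eqref{mono}. The second computation, for $x\in-C=w_0C$, now shows that $\HH(V\otimes Z,Z(\lambda))$ lies in levels $\geq0$.

On the other hand, the Koszul resolution gives $i^*i_*\cO=\bigoplus_j\ext j\fv^*\otimes\cO\{2j\}[j]$. So the summand of $\HH(V\otimes Z,Z(\lambda))$ with $(a,n)=(-2j,-j-m)$ is $\Ext^m_B(V,\ext j\fv\otimes k_\lambda)$. Its level is $j-m$, so it vanishes for $m>j$. Since $H^m(G/B,M\otimes\cO)=H^m(B,k[G]\otimes M)$ for any $B$-module $M$, Fact \ref{B}(c) finishes the proof.

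(b) In the two linear cases we use Koszul complexes, as in \cite{Br} and \cite{KLT}. Let $Y'=\fb$ in case (N), and $Y'=\fu^\perp$ in case (N$^*$). Then $\fv=(Y/Y')^*$ is $\fb^\perp$ or $\fu$ respectively, and $\Sym Y'^*$ has a resolution with $j$-th term $\Sym Y^*\otimes\ext j\fv$. Since $Y$ is a $G$-module, (a) gives
\begin{equation}\label{groth}
H^{>0}(G\times^BY',\cO(\lambda))=0.
\end{equation}
The $B$-module $Y'/Y_B$ is trivial. So $\cO_{\Xt}$ has a Koszul resolution by trivial bundles on $G\times^BY'$, and the claim follows.

In case (U), consider the higher direct images of $\cO(\lambda)$ under the proper map $\Xt\to G$. The fiber over $1$ is $G/B$. If $I$ is its ideal, then $I^n/I^{n+1}=\Sym^n\fu^*\otimes\cO_{G/B}$. By case (N) and the theorem on formal functions, the higher direct images vanish near $1$. Their supports are closed conjugation-invariant subsets of the unipotent variety. Such a subset contains $1$ unless it is empty, because a regular cocharacter contracts $U$ to $1$.
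\end{proof}

\begin{Rem}
The range of $\lambda$ is optimal. For $p=0$ the condition on $\lambda$ is necessary for (b), by \cite[Theorem 2.4]{Br}. By semicontinuity it is necessary for every $p$ in cases (N) and (N$^*$).
\end{Rem}

\section{Main result}\label{mr}

Now $G$ is any connected reductive group, and we are in any of the three cases. Put $\D=D^b(Coh^G(X))$ and $A_\mu=\pi_*\cO(\mu)$ for $\mu\in\Lambda$. For a simple root $\alpha$, the subvariety $Y_\alpha=Y_B\cap s_\alpha Y_B$ is stable under $P_\alpha$, and is cut out of $Y_B$ by a $B$-eigenfunction of weight $\alpha$. For an irreducible closed $Z\subset X$, let $e(Z)$ be the dimension of the fiber of $\pi$ over the generic point of $Z$. The first lemma collects the standard geometry.

\begin{Lem}\label{geom}
a) The map $f$ is finite and bijective, $X$ is normal, and $\pi$ is proper and birational. We have $2e(Z)\leq\codim Z$ for all $Z$.

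b) $A_0=\cO_X$. The functor $\DD=R\mathcal Hom(-,\cO_X)$ is an anti-autoequivalence of $\D$, and $\DD A_\mu\cong A_{-\mu}$.
\end{Lem}

\begin{proof}
(a) Take two points in the fiber of $\Xt\to Y$ over $y$. Using the action of $G$, we may assume that they are $B$ and $wB\in G/B$, so that $y\in Y_B\cap wY_B$. Let $w_i=s_{\alpha_1}\cdots s_{\alpha_i}$ be the initial segments of a reduced expression for $w$. Comparing sets of roots, we see that $y\in w_iY_B$ for all $i$. So $y\in w_{i-1}Y_{\alpha_i}$, and the lines $w_{i-1}P_{\alpha_i}/B$ join our two points inside the fiber. Thus the fibers are connected, and the finite map $f$ is bijective.

The variety $\Xt\times_Y\Xt$ is the union over $w\in W$ of bundles with base of dimension $d+l(w)$ and fiber $Y_B\cap wY_B$ of dimension $d-l(w)$, where $l$ is the length. Hence $\dim Z+2e(Z)\leq2d$. For $Z=X$ we also have $\dim X+e(X)=2d$, so $e(X)=0$. The other claims are general properties of the Stein factorization.

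(b) The first claim follows from Theorem \ref{van}(b). The canonical bundle of $G/B$ is $\cO(-2\rho)$, and $Y_B$ has a volume form which is a $B$-eigenvector of weight $2\rho$. So the canonical bundle of $\Xt$ is equivariantly trivial. Grothendieck duality on $X$, shifted by $[-2d]$, therefore sends $A_\mu$ to $A_{-\mu}$. Taking $\mu=0$, we see that the shifted dualizing complex is $\cO_X$.
\end{proof}

For $\lambda\in\Lambda^+$, let $\D_{<\lambda}$ be generated by the $A_\nu$ with $\nu\in\Lambda^+$ and $\nu<\lambda$. Let $V_\lambda$ be the Weyl module of highest weight $\lambda$.

\begin{Prop}\label{W}
For $\lambda\in\Lambda^+$ and $w\in W$ we have $A_{w\lambda}\equiv A_\lambda\bmod\D_{<\lambda}$.
\end{Prop}

\begin{proof}
We use induction on $\lambda$, and Demazure's argument as in \cite[Proposition 3]{B1}. It suffices to compare $A_\mu$ with $A_{s_\alpha\mu}$, where $\mu\in W\lambda$ and $n=\pair\mu\alpha>0$. Let $M=(\ind_B^{P_\alpha}k_{\mu-\rho})\otimes k_\rho$. If $\rho\notin\Lambda$, we form this module for a central cover of $G$; it descends to $B$ because its weights $\mu,\dots,\mu-(n-1)\alpha$ lie in $\Lambda$. Tensor $M$ with the sequence
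$$0\to\cO\to\cO(-\alpha)\to\cO_{G\times^BY_\alpha}(-\alpha)\to0 .$$
The last term becomes a sum of copies of $\cO_{\mathbb P^1}(-1)$ on each fiber of $G\times^BY_\alpha\to G\times^{P_\alpha}Y_\alpha$. The restriction of $\pi$ factors through this map, because $X$ is affine. Hence $\pi_*(M\otimes\cO)\cong\pi_*(M\otimes\cO(-\alpha))$.

The weights $\mu-j\alpha$ with $0<j<n$ are conjugate to dominant weights smaller than $\lambda$. By induction $A_{\mu-j\alpha}\in\D_{<\lambda}$. So the two sides are congruent to $A_\mu$ and $A_{s_\alpha\mu}$ respectively.
\end{proof}

\begin{Prop}\label{homs}
Let $\lambda,\mu\in\Lambda^+$.

a) $\Hom^\bullet(A_{w\mu},A_\lambda)=0$ for all $w\in W$, unless $\lambda\leq\mu$.

b) $\Hom^\bullet(A_{w_0\mu},A_\lambda)=0$ unless $\lambda=\mu$.

c) $\Hom^{<0}(A_\lambda,A_\lambda)=0$ and $\End(A_\lambda)=k$.
\end{Prop}

\begin{proof}
(a) By adjunction and Fact \ref{B}(a),
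\begin{equation}\label{VA}
\Hom^\bullet(V_\mu\otimes\cO_X,A_\lambda)=\Ext^\bullet_B(V_\mu,k[Y_B]\otimes k_\lambda)=
\begin{cases}0&\text{if }\lambda\not\leq\mu,\\ k&\text{if }\lambda=\mu.\end{cases}
\end{equation}
Let $\lambda\not\leq\mu$. By induction on $\mu$ we may assume that $A_\lambda\in\D_{<\mu}^\perp$. By Proposition \ref{W}, the complexes $R\Hom(A_{w\mu},A_\lambda)$ are then all isomorphic to one complex $K$, which is bounded below. The object $V_\mu\otimes\cO_X=\pi_*(V_\mu\otimes\cO)$ is filtered by the $A_\nu$, where $\nu$ runs over the weights of $V_\mu$. So \eqref{VA} says that the zero complex is filtered by $|W\mu|$ copies of $K$. If $K\neq0$, the lowest cohomology of the first copy survives in any such extension. Hence $K=0$.

(b) By (a) we may assume that $\lambda<\mu$. Duality identifies our space with $\Hom^\bullet(A_{-\lambda},A_{-w_0\mu})$. This vanishes by (a), since $-w_0\mu\not\leq-w_0\lambda$.

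(c) By Theorem \ref{van}(b) and Lemma \ref{geom}(a), $A_\lambda$ is a torsion-free sheaf of rank one on a normal variety. So it has no negative self-extensions, and $\End(A_\lambda)=k[X]^G=k[Y_B]^B=k$.
\end{proof}

We recall the definitions from \cite{B1}. Let $\{\nabla^i\}$ be a totally ordered set of objects of a triangulated category. It is \emph{quasi-exceptional} if $\Hom^\bullet(\nabla^i,\nabla^j)=0$ for $i<j$, and each $\nabla^i$ has no negative self-extensions and a division ring of endomorphisms. A set $\{\Delta_i\}$ is \emph{dual} to it if $\Hom^\bullet(\Delta_i,\nabla^j)=0$ for $i>j$, and $\Delta_i\cong\nabla^i$ in the quotient by the subcategory generated by the $\nabla^j$, $j<i$.

\begin{Fact}[{\cite[Lemmas 2 and 4, Propositions 1 and 2]{B1}}]\label{qe}
Let $\nabla^1,\nabla^2,\dots$ be a quasi-exceptional set generating $\cC$, with a dual set $\{\Delta_i\}$. Let $\cC_n$ be generated by $\nabla^1,\dots,\nabla^n$.

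a) There is a bounded $t$-structure for which $\cC^{\leq0}$ consists of the objects filtered by the $\Delta_i[m]$, $m\geq0$, and $\cC^{\geq0}$ of those filtered by the $\nabla^i[m]$, $m\leq0$.

b) Its heart is of finite length, and is quasi-hereditary in the sense of \cite{B1}. The simple objects are the images $L_i$ of canonical maps $H^0(\Delta_i)\to H^0(\nabla^i)$, and are pairwise non-isomorphic. The kernel and the cokernel of such a map have only composition factors $L_j$ with $j<i$.

c) Any $F\in\cC_n$ fits in triangles $F'\to F\to F''$ and $\Pi_nF\to F\to F'''$ with $F',F'''\in\cC_{n-1}$, where $F''$ is filtered by shifts of $\nabla^n$, and $\Pi_nF$ by shifts of $\Delta_n$. The functor $\Pi_n$ is triangulated, kills $\cC_{n-1}$ and fixes $\Delta_n$.
\end{Fact}

By an \emph{enumeration} of $\Lambda^+$ we mean a list $\lambda_1,\lambda_2,\dots$ in which $\lambda_i<\lambda_j$ implies $i<j$. For any $\lambda$ there is an enumeration which begins with the finitely many dominant weights $\leq\lambda$.

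\begin{Prop}\label{gen}
The objects $A_\lambda$, $\lambda\in\Lambda^+$, generate $\D$.
\end{Prop}

\begin{proof}
Let $\D'$ be the subcategory they generate. It contains $\pi_*D^b(Coh^G(\Xt))$, by Lemma \ref{lines} and Proposition \ref{W}. For $F\in\D$, the projection formula and Lemma \ref{geom}(b) give $\pi_*\pi^*F\cong F$. The complex $\pi^*F$ may be unbounded below, so we truncate it:
$$\pi_*\tau_{<-n}\pi^*F\to F\to\pi_*\tau_{\geq-n}\pi^*F .$$
The first term of this triangle has cohomology only in degrees $<d-n$. For large $n$ the first arrow is therefore zero, and $F$ is a direct summand of an object of $\D'$.

By Propositions \ref{W} and \ref{homs}, Fact \ref{qe} applies to $\D'$, with $\nabla^i=A_{\lambda_i}$ and $\Delta_i=A_{w_0\lambda_i}$. Thus $\D'$ has a bounded $t$-structure. Idempotents split in any triangulated category with a bounded $t$-structure \cite{LC}. Hence $F\in\D'$.
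\end{proof}

Together, the last three propositions prove the main theorem.

\begin{Thm}\label{main}
Let $G$ be a connected reductive group over an algebraically closed field of arbitrary characteristic, and consider any of the cases {\rm(U)}, {\rm(N)}, {\rm(N$^*$)}. For every total order on $\Lambda^+$ refining $\leq$, the objects $A_\lambda$, $\lambda\in\Lambda^+$, form a quasi-exceptional set which generates $D^b(Coh^G(X))$, and the objects $A_{w_0\lambda}$ form its dual set. \qed
\end{Thm}

\subsection{Comparison of $X$ with $X_0$}
We call $p$ a \emph{torsion prime} for $G$ if the ring $CH^*(G/B)\otimes k$ is not generated by the classes $c_1(\cO(\chi))$, $\chi\in\Lambda$. By \cite{De}, these are the prime divisors of the order of the fundamental group of the derived group, together with: $2$ for a factor of type $B_n$ ($n\geq3$), $D_n$ ($n\geq4$) or $G_2$; $2,3$ for a factor $F_4$, $E_6$ or $E_7$; and $2,3,5$ for a factor $E_8$.

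\begin{Thm}\label{sharp}
a) The conclusion of Theorem \ref{main} holds for the objects $f_*A_\lambda$, $f_*A_{w_0\lambda}$ of $D^b(Coh^G(X_0))$ if and only if $f$ is an isomorphism.

b) In case {\rm(U)} this is so for every $p$, provided that the derived group of $G$ is simply connected.

c) In case {\rm(N)} this is so if and only if $p$ is not a torsion prime for $G$.
\end{Thm}

\begin{proof}
(a) Assume that the conclusion holds on $X_0$, and apply Fact \ref{qe} to an enumeration with $\lambda_1=0$. As in \eqref{VA}, we have $\Hom^\bullet(\cO_{X_0},\nabla^n)=0$ for $n>1$. Suppose that $\cO_{X_0}\in\cC_n$ with $n>1$. Then the object $F''$ of Fact \ref{qe}(c) satisfies $\Hom^\bullet(F'',\nabla^n)=0$, so $F''=0$ and $\cO_{X_0}\in\cC_{n-1}$. Thus $\cO_{X_0}\in\cC_1$.

The heart of $\cC_1$ consists of the iterated extensions of the sheaf $f_*\cO_X$. So the $t$-structure of $\cC_1$ is induced by the usual one, and $\cO_{X_0}$ is such an extension. Comparing ranks, we get $f_*\cO_X\cong\cO_{X_0}$. Hence the finite map $f$ is an isomorphism. The converse is Theorem \ref{main}.

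(b) In this case $X_0$ is normal \cite{St1}, and $\Xt\to X_0$ is birational \cite[Theorem 1.1]{St2}.

(c) Put $S=k[\g]$ and $R=\Gamma(G\times^B\fb,\cO)$. On $G/B$, the sheaf of algebras $\Sym\fb^*\otimes\cO$ is resolved by the Koszul dg algebra with terms $S\otimes\Omega^j$. Its differential vanishes modulo the augmentation ideal of $S$. Using \eqref{groth} with $\lambda=0$, we get isomorphisms of rings
$$R\otimes_Sk\cong\bigoplus_jH^j(G/B,\Omega^j)\cong CH^*(G/B)\otimes k.$$
The second one is given by the cycle class map, which is bijective for flag varieties over any field (see \cite{To}).

For $\chi\in\Lambda$, the linear function $d\chi\in(\fb/\fu)^*\subset R$ goes to its coboundary in $H^1(\Omega^1)$ for the sequence $0\to\fb^\perp\to\g^*\to\fb^*\to0$. This is, up to sign, the Atiyah class $c_1(\cO(\chi))$. The second Koszul resolution in the proof of Theorem \ref{van}(b) shows that $k[X]$ is the quotient of $R$ by the ideal generated by the $d\chi$. Therefore
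$$k[X]\otimes_Sk\cong\bigl(CH^*(G/B)\otimes k\bigr)\big/\bigl(c_1(\cO(\chi)),\ \chi\in\Lambda\bigr).$$
The map $f$ is an isomorphism exactly when $S\to k[X]$ is onto. By the graded Nakayama lemma this means that the last ring is $k$, that is, that $p$ is not a torsion prime.
\end{proof}

\subsection{Orbits and the perverse coherent $t$-structure}
Let $(\D^{\leq0},\D^{\geq0})$ be the $t$-structure given by Theorem \ref{main} and Fact \ref{qe}, and let $\cP$ be its heart. By Fact \ref{qe}(a), it does not depend on the enumeration, and $\D^{\geq0}=\DD\D^{\leq0}$. We write $\mathcal H^i$ for ordinary cohomology sheaves.

\begin{Lem}\label{est}
a) Let $Z\subset X$ be irreducible and closed, and let $F\in\D^{\leq0}$ or $F=A_\mu$. Then $\mathcal H^i(F)$ vanishes at the generic point of $Z$ for $i>e(Z)$.

b) If the support of $\F\in Coh^G(X)$ has codimension $c$, then $\F[-m]\in\D^{\leq0}$ for $m\leq\lceil c/2\rceil$.
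\end{Lem}

\begin{proof}
(a) For $A_\mu$ this is the usual bound on higher direct images. The general case follows from Fact \ref{qe}(a).

(b) By Lemma \ref{geom}(a), the complex $\pi^*\F$ is supported in codimension at least $\lceil c/2\rceil$. It lies in degrees $\leq0$, and $\Xt$ is smooth. Hence
$$\Hom^i(\F,A_\lambda)=\Hom^i(\pi^*\F,\cO(\lambda))=0\qquad\text{for }i<\lceil c/2\rceil .$$
So $\F[-m]$ has no nonzero morphisms to $\D^{\geq1}$.
\end{proof}

\begin{Cor}\label{fin}
The group $G$ has finitely many orbits on $X$, and hence on $X_0$. For every orbit $O\subset X$ and $x\in O$ we have $\codim O=2\dim\pi^{-1}(x)$.
\end{Cor}

\begin{proof}
Let $Z\subset X$ be irreducible, closed and $G$-stable, of codimension $c$. Applying both parts of Lemma \ref{est} to $\cO_Z[-\lceil c/2\rceil]$, we get $\lceil c/2\rceil\leq e(Z)$. Together with Lemma \ref{geom}(a) this gives $c=2e(Z)$. In particular $c$ is even.

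Suppose that $Z$ has no dense orbit. By Rosenlicht's theorem it then has a nonconstant invariant rational function. The closure of a component of a nonempty level set is $G$-stable, as $G$ is connected, and has odd codimension $c+1$. This is impossible. So every such $Z$ has a dense orbit, and finiteness follows by Noetherian induction.
\end{proof}

\begin{Cor}\label{perv}
a) We have
$$\D^{\leq0}=\{F\mid\codim\supp\mathcal H^i(F)\geq2i\text{ for all }i\},\qquad\D^{\geq0}=\DD\D^{\leq0}.$$
Thus our $t$-structure is the perverse coherent $t$-structure of \cite{AB} for the middle perversity $O\mapsto\frac12\codim O$.

b) All $A_\mu$ lie in $\cP$. The category $\cP$ is quasi-hereditary in the sense of \cite{B1}, with costandard objects $A_\lambda$ and standard objects $A_{w_0\lambda}$, $\lambda\in\Lambda^+$.
\end{Cor}

\begin{proof}
The two inclusions in the formula for $\D^{\leq0}$ follow from the two parts of Lemma \ref{est}. Part (a) of that lemma then gives $A_\mu\in\D^{\leq0}$, and duality gives $A_\mu\in\D^{\geq0}$. The rest is Fact \ref{qe}(b).
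\end{proof}

Let $L_\lambda$ be the simple object attached to $\lambda$ by Fact \ref{qe}(b). The space $\Hom(L_\mu,A_\lambda)$ embeds in $\Hom(A_{w_0\mu},A_\lambda)$. By Propositions \ref{W} and \ref{homs}, the latter is $0$ for $\mu\neq\lambda$ and $k$ for $\mu=\lambda$. So $L_\lambda$ is the socle of $A_\lambda$, and does not depend on the enumeration. Also $\End(L_\lambda)=k$, so all Hom spaces in $\cP$ are finite dimensional.

The objects $M_n$ in the next proof were introduced in \cite{B1}. In good characteristic, Minn-Thu-Aye \cite{M} used them to show that the graded version of $\cP$ is properly stratified.

\begin{Prop}\label{dereq}
The realization functor $D^b(\cP)\to\D$ is an equivalence.
\end{Prop}

\begin{proof}
Fix an enumeration, and use the notation of Fact \ref{qe} with $\cC=\D$. Let $\cP_n$ be the Serre subcategory generated by $L_1,\dots,L_n$. Call $P\in\cP_n$ \emph{$n$-acyclic} if $\Hom_\D^{>0}(P,\cP_n)=0$. By the effaceability criterion \cite[3.1.16]{BBD}, it suffices to show that every object of $\cP_n$ is a quotient of an $n$-acyclic one. Such objects are projective in $\cP_n$, so it is enough to cover the simple objects. We use induction on $n$.

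Put $M_n=\Pi_n(V_{\lambda_n}\otimes\cO_X)$. By Proposition \ref{W} it is filtered by $|W\lambda_n|$ copies of $\Delta_n$. So it lies in $\cP_n$, maps onto $L_n$, and is left orthogonal to $\cC_{n-1}$. By \eqref{VA},
$$\Hom^\bullet(M_n,L_n)=\Hom^\bullet(M_n,\nabla^n)=\Hom^\bullet(V_{\lambda_n}\otimes\cO_X,\nabla^n)=k .$$
Thus $M_n$ is $n$-acyclic.

Now let $P$ be $(n-1)$-acyclic. Since $\Hom^\bullet(P,\nabla^n)=0$, we have $\Hom^i(P,L_n)=\Hom^{i-1}(P,\nabla^n/L_n)$. Hence $\Hom^{\geq2}(P,\cP_n)=0$, and $H=\Hom^1(P,M_n)$ is finite dimensional. Form the universal extension
$$0\to H^*\otimes M_n\to P'\to P\to0 .$$
Then $\Hom^{\geq2}(P',\cP_n)=0$, so the functor $\Hom^1(P',-)$ is right exact on $\cP_n$. It vanishes on $\cP_{n-1}$ and on $M_n$, hence also on $L_n$. So $P'$ is $n$-acyclic and maps onto $P$.
\end{proof}

By Corollary \ref{fin} all orbits have even codimension, so the middle perversity is strictly monotone and comonotone. By \cite[\S4]{AB}, the simple objects of $\cP$ are then indexed by $\mathbf O$. The object $IC_{O,L}$ is supported on $\overline O$, and restricts to $L[-\frac12\codim O]$ on $O$.

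\begin{Cor}\label{LV}
For every $G$ and $p$, and in each of the three cases, there is a unique bijection $\lambda\mapsto(O,L)$ from $\Lambda^+$ to $\mathbf O$ such that $\Hom(IC_{O,L},A_\lambda)\neq0$. The classes $[A_\lambda]$ and the classes $[IC_{O,L}]$ form two bases of $K^0(\D)$. If $\lambda$ corresponds to $(O,L)$, then
$$[IC_{O,L}]\in[A_\lambda]+\sum_{\mu\in\Lambda^+,\ \mu<\lambda}\mathbb Z\,[A_\mu].$$
\end{Cor}

\begin{proof}
Define the bijection by $L_\lambda\cong IC_{O,L}$. The stated property characterizes it, because $L_\lambda$ is the socle of $A_\lambda$. Apply Fact \ref{qe}(b) to an enumeration which begins with the dominant weights $\leq\lambda$. It shows that $A_\lambda/L_\lambda$ has only composition factors $L_\mu$ with $\mu<\lambda$. The classes of the simple objects form a basis of $K^0(\D)$, and the remaining claims follow by inverting a unitriangular matrix.
\end{proof}

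\begin{thebibliography}{BGMRR}

\bibitem[A]{A} P.~Achar, \emph{Perverse coherent sheaves on the nilpotent cone in good characteristic}, Proc. Sympos. Pure Math. 86 (2012); arXiv:1109.2813.

\bibitem[AHR]{AHR} P.~Achar, W.~Hardesty, S.~Riche, \emph{Integral exotic sheaves and the modular Lusztig--Vogan bijection}, arXiv:1810.08897.

\bibitem[AB]{AB} D.~Arinkin, R.~Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math. J. 10 (2010); arXiv:0902.0349.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[B1]{B1} R.~Bezrukavnikov, \emph{Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone}, Represent. Theory 7 (2003); arXiv:math/0102039.

\bibitem[B2]{B2} R.~Bezrukavnikov, \emph{Cohomology of tilting modules over quantum groups and $t$-structures on derived categories of coherent sheaves}, Invent. Math. 166 (2006).

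\bibitem[BGMRR]{BGMRR} R.~Bezrukavnikov, D.~Gaitsgory, I.~Mirkovi\'c, S.~Riche, L.~Rider, \emph{An Iwahori--Whittaker model for the Satake category}, J. \'Ec. polytech. Math. 6 (2019).

\bibitem[BM]{BM} R.~Bezrukavnikov, I.~Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).

\bibitem[BR]{BR} R.~Bezrukavnikov, S.~Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[Br]{Br} B.~Broer, \emph{Line bundles on the cotangent bundle of the flag variety}, Invent. Math. 113 (1993), 1--20.

\bibitem[De]{De} M.~Demazure, \emph{Invariants sym\'etriques entiers des groupes de Weyl et torsion}, Invent. Math. 21 (1973).

\bibitem[HS]{HS} D.~Holt, N.~Spaltenstein, \emph{Nilpotent orbits of exceptional Lie algebras over algebraically closed fields of bad characteristic}, J. Austral. Math. Soc. Ser. A 38 (1985).

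\bibitem[J]{J} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[KLT]{KLT} S.~Kumar, N.~Lauritzen, J.~F.~Thomsen, \emph{Frobenius splitting of cotangent bundles of flag varieties}, Invent. Math. 136 (1999), 603--621.

\bibitem[LC]{LC} J.~Le, X.-W.~Chen, \emph{Karoubianness of a triangulated category}, J. Algebra 310 (2007).

\bibitem[L]{L} G.~Lusztig, \emph{On the finiteness of the number of unipotent classes}, Invent. Math. 34 (1976).

\bibitem[MR]{MR} C.~Mautner, S.~Riche, \emph{On the exotic $t$-structure in positive characteristic}, Int. Math. Res. Not. (2016).

\bibitem[M]{M} M.~Minn-Thu-Aye, \emph{Multiplicity formulas for perverse coherent sheaves on the nilpotent cone}, Ph.D. thesis, Louisiana State University, 2013.

\bibitem[Sp]{Sp} N.~Spaltenstein, \emph{Classes unipotentes et sous-groupes de Borel}, Lecture Notes in Math. 946, Springer, 1982.

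\bibitem[St1]{St1} R.~Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).

\bibitem[St2]{St2} R.~Steinberg, \emph{On the desingularization of the unipotent variety}, Invent. Math. 36 (1976).

\bibitem[To]{To} B.~Totaro, \emph{Hodge theory of classifying stacks}, Duke Math. J. 167 (2018).

\bibitem[X]{X} T.~Xue, \emph{Nilpotent coadjoint orbits in small characteristic}, J. Algebra 397 (2014).

\end{thebibliography}

\end{document}
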